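\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Rinv}{R^{\rm inv}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Arg}{\operatorname{Arg}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title{On three-manifolds with invertible Hodge--Dirac operator}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study complete Riemannian three-manifolds on which $d+d^*$ is invertible. We prove that zero lies in the spectrum of the Laplacian on forms whenever the geometry is bounded and the first homology group is finite, and we construct a complete metric on $\RR^3$ for which zero is not in the spectrum. This settles Lott's zero-in-the-spectrum question for simply connected three-manifolds, both with and without bounded geometry. A quantitative form of the obstruction shows that closed three-manifolds with uniformly bounded geometry and uniformly positive Laplacian on one-forms have torsion homology which grows exponentially with the volume.
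\end{abstract}

\maketitle

\section{Introduction}

All manifolds in this paper are smooth, connected and oriented. On a complete Riemannian manifold $(X,g)$ we consider the Hodge--Dirac operator $D=d+d^*$, acting on forms of all degrees, and its square, the Laplacian $\Delta$. Both are essentially self-adjoint on compactly supported forms, and in dimension three so is the operator $*d$ on one-forms \cite{Chernoff}. We write $\|\cdot\|$ for the $L^2$-norm. If $w$ is a bounded Lipschitz function then
\begin{equation} \label{leibniz}
D(w\alpha)=wD\alpha+dw\cdot\alpha,
\qquad |dw\cdot\alpha|=|dw|\,|\alpha|,
\end{equation}
where the dot is Clifford multiplication.

\begin{definition}
Let $\Rinv(X)$ be the set of complete metrics on $X$ for which $D$ has a bounded inverse, that is, for which zero is not in the spectrum of $\Delta$ in any degree. A complete three-manifold has gap $\epsilon>0$ if $\|D\theta\|\geq\epsilon\|\theta\|$ for all compactly supported one-forms $\theta$.
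\end{definition}

This inequality then holds for all one-forms $\theta\in L^2$ with $D\theta\in L^2$, and by Hodge duality also for two-forms. On a closed manifold the constants lie in the kernel of $D$, so $\Rinv(X)$ is empty. A closed three-manifold has gap $\epsilon$ exactly if its first Betti number vanishes and the first positive eigenvalues of $\Delta$ on functions and on coexact one-forms are both at least $\epsilon^2$.

\begin{prop} \label{prop:limits}
A smooth pointed limit of complete three-manifolds with gap $\epsilon$ has gap $\epsilon$. If $(X,g)$ has gap $\epsilon$ and infinite volume then $\Delta\geq\epsilon^2$ in all degrees, so $g\in\Rinv(X)$.
\end{prop}

\begin{proof}
A compactly supported form on the limit can be transplanted to the approximating manifolds, which proves the first claim. The non-zero spectrum of $d^*d$ on functions is contained in the spectrum of $\Delta$ on one-forms, and $d^*d$ has no kernel if the volume is infinite. The Hodge star takes care of degrees two and three.
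\end{proof}

\begin{definition}
A complete manifold has $\iota$-bounded geometry if its sectional curvatures lie in $[-1,1]$ and its injectivity radius is at least $\iota>0$. It has bounded geometry if this holds for some $\iota$ after scaling.
\end{definition}

Lott's zero-in-the-spectrum question \cite{Lott96} asks whether $\Rinv(X)$ is always empty. It extends conjectures of Gromov \cite{Gromov86,Gromov93} on aspherical and uniformly contractible manifolds. Lott answered it positively for surfaces, while Farber and Weinberger \cite{FW} found simply connected counterexamples of bounded geometry in all dimensions $n\geq6$. In dimension three the positive results we know of require further structure. They concern universal covers of closed manifolds \cite{Lott96,LottLueck}, hyperbolic manifolds \cite{Lott97}, or manifolds satisfying large scale conditions such as uniform contractibility together with finite asymptotic dimension \cite{Yu}. For general simply connected three-manifolds, and already for $\RR^3$, the question appears to have been open, with or without bounded geometry.

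There is a companion problem for closed three-manifolds: how much torsion homology is forced by a spectral gap? For the background on torsion growth see \cite{BV}. Abdurrahman, Adve, Giri, Lowe and Zung \cite{AAGLZ} proved exponential growth for hyperbolic rational homology spheres with a gap on coexact one-forms, assuming a bound on the number of generators of the fundamental group. Further examples with such a gap are given in \cite{LinLip}. Zung \cite{Zung} constructed rational homology spheres which are good expanders in all dimensions, and showed that such expansion forces a large torsion group. To our knowledge an exponential lower bound was not known in this setting.

Our approach has parallels with that of Dahl \cite{Dahl}, who treats invertibility of the spin Dirac operator as a condition to be handled like positive scalar curvature. Metrics are assembled from generalized cylinders, estimates are localized by slowly varying cut-off functions, and the index theorem supplies obstructions. We study the analogous condition for $d+d^*$, for which scalar curvature gives no control. In Section \ref{Sec:Constructions} we attach a sequence of generalized cylinders to a ball and prove that $\Rinv(\RR^3)$ is not empty (Theorem \ref{thm:R3}). In Section \ref{Sec:Index} we use the index theorem to show that if the geometry is bounded and $D$ is invertible, then every ball of a certain fixed radius contains a loop which is non-zero in $H_1(X;\ZZ)$ (Theorem \ref{thm:zero}). In Section \ref{Sec:Torsion} a cut-off argument shows that distant loops of this kind are independent. The outcome is Theorem \ref{thm:torsion}, the inequality
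$$
|H_1(X;\ZZ)|\geq e^{c\vol(X)},\qquad c=c(\epsilon,\iota)>0,
$$
for all three-manifolds of large volume with $\iota$-bounded geometry and gap $\epsilon$. Sections \ref{Sec:Index} and \ref{Sec:Torsion} can be read independently of Section \ref{Sec:Constructions}.

\section{Constructions}
\label{Sec:Constructions}

We will give the end of $\RR^3$ a metric $dt^2+g_t$, where the $g_t$ are metrics on the two-sphere with exponentially growing area. In \cite[Prop. 2.3]{Dahl} a cylinder inherits a spectral gap from its cross-sections, provided these vary slowly. That mechanism is unavailable here, since by Hersch's inequality \cite{Hersch} a sphere of large area has small positive eigenvalues. Instead we concentrate the area in many small discs and braid the discs quickly. In this section $C$ denotes absolute constants.

\subsection{Generalized cylinders over the sphere}

Let $S=\CC\cup\{\infty\}$, let $dA$ be the Euclidean area form, and let $g_0$ be the round metric with area form $\omega=\pi^{-1}(1+|x|^2)^{-2}dA$. For an orientation preserving diffeomorphism $\phi$ of $S$ and an area form $\mu$, let $g(\phi,\mu)$ be the metric conformal to $\phi^*g_0$ with area form $\mu$. The $L^2$-norm of a one-form $\gamma$ depends only on $\phi$ and is written $\|\gamma\|_\phi$. The norm of a two-form $b$ is given by $\|b\|_\mu^2=\int_S(b/\mu)^2\mu$.

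If $b$ is an $L^2$ two-form of integral zero, let $P_\phi b$ be its primitive which is coexact for $\phi^*g_0$. Set $P=P_{\id}$ and $|b|_-=\|Pb\|_{\id}$. If $b$ has compact support in $\CC$ then
\begin{equation} \label{coulomb}
\begin{split}
Pb&=\frac1{2\pi}\int_y d_x\arg(x-y)\,b(y),\\
|b|_-^2&=-\frac1{2\pi}\iint\log|x-y|\,b(x)b(y),
\end{split}
\end{equation}
and in general $P_\phi b=\phi^*P\phi_*b$.

Equip $I\times S$ with a metric $dt^2+g(\phi_t,\mu_t)$. An exact two-form on $I\times S$ can be written $\beta=b_t+dt\wedge\gamma_t$, where $\int_Sb_t=0$ and $\dot b_t=d\gamma_t$. Its norm is
$$
\|\beta\|^2=\int_I\left(\|b_t\|_{\mu_t}^2+\|\gamma_t\|_{\phi_t}^2\right)dt .
$$
Define
$$
\cH_I(\beta)=2\int_I\int_S\gamma_t\wedge Pb_t\,dt .
$$
This quantity does not depend on $\phi_t$ or $\mu_t$. It computes the helicity of $\beta$, see \cite{AK} for this notion and its relation to linking and braiding.

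\begin{lemma} \label{lem:helicity}
If $\beta=d\theta$ has compact support in the interior of $I\times S$ then $\int\theta\wedge\beta=\cH_I(\beta)$.
\end{lemma}

\begin{proof}
Two primitives differ by an exact form, so any primitive may be used. Let $\alpha=Pb$. The closed form $\dot\alpha-\gamma$ on $S$ equals $du$ for a function $u$ of mean zero, and $\theta=\alpha+u\,dt$ is a primitive of $\beta$. We have $\theta\wedge\beta=dt\wedge(\gamma\wedge\alpha+ub)$ and
$$
\int_Sub=-\int_Sdu\wedge\alpha=\int_S\gamma\wedge\alpha-\int_S\dot\alpha\wedge\alpha .
$$
The last integral vanishes since $\alpha$ and $\dot\alpha$ are both coexact for $g_0$.
\end{proof}

\subsection{Braids}

A \emph{configuration} consists of an integer $a\geq16$, a set $J\subset\CC$ of $m=5a^2$ consecutive integers, and radii $r_j\in\{e^{-a},e^{-2a}\}$ for $j\in J$. Let $V_j\subset U_j$ be the discs around $j$ of radii $r_j$ and $a^{-2}$, and let $V=\bigcup V_j$. As $\log(a^{-2}/r_j)\geq a/2$, logarithmic cut-offs give a smooth function $\psi:S\to[0,1]$, equal to one on $V$ and supported in $\bigcup U_j$, with
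\begin{equation} \label{psi}
\int_{U_j}|d\psi|^2dA\leq C/a .
\end{equation}
Fix once and for all a smooth non-negative two-form of integral one supported in the open unit disc. Translating and scaling it gives such a form $\nu_j$ on $V_j$. For a two-form $b$ supported in $V$ set
$$
[b]^2=\sum_jr_j^2\int_{V_j}(b/dA)^2dA,\qquad b_j=\int_{V_j}b .
$$
The Cauchy--Schwarz inequality gives
\begin{equation} \label{CS}
\sum_jb_j^2\leq\pi[b]^2,\qquad\|b\|_{L^1}^2\leq\pi m[b]^2 .
\end{equation}

Call $\phi$ \emph{admissible} if it is the identity near $\infty$ and a translation on each $U_j$. For such $\phi$ and any $b$ of integral zero define a function $L_\phi b$ by
$$
dL_\phi b=P_\phi b-Pb,\qquad L_\phi b(\infty)=0 .
$$
The normalization makes sense because the function is harmonic near $\infty$. Set
$$
Q_\phi b=P_\phi b-d(\psi L_\phi b),\qquad q_\phi(b)=\|Q_\phi b\|_\phi^2 .
$$
Thus $Q_\phi b$ is another primitive of $b$.

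Suppose $\phi$ varies in a compact smooth family of admissible maps which are all the identity on a fixed round disc centred at $\infty$. Then $L_\phi b$ minimizes $\|Pb+du\|_\phi$ among the functions $u\in H^1(S)$ with mean zero on this disc. The norms $\|\cdot\|_\phi$ are uniformly equivalent and vary smoothly. Hence $L_\phi$ is a smooth family of bounded operators from the norm $|\cdot|_-$ to $H^1(S)$, and the forms $q_\phi$ are uniformly bounded with respect to $|\cdot|_-$.

\begin{lemma} \label{lem:braid}
For every configuration there is a smooth $1$-periodic family $\Phi_\tau$ of admissible maps, supported in a fixed compact subset of $\CC$ and equal to the identity for $\tau$ near $0$, such that
$$
\bar q(b):=\int_0^1q_{\Phi_\tau}(b)\,d\tau\leq Ca[b]^2
$$
for all $b$ supported in $V$ with integral zero.
\end{lemma}

\begin{proof}
Two neighbouring integers can be exchanged by a half turn, in either direction, around their midpoint. During this motion all points keep mutual distance at least one. For each permutation $p$ of $J$ choose a shortest sequence of exchanges of neighbours which produces $p$. In such a sequence any two points are exchanged at most once. Given signs $s_{ij}=s_{ji}\in\{\pm1\}$, let $s_{ij}$ prescribe the direction of the half turn exchanging the points which started at $i$ and $j$. Move the discs $U_j$ along by translations, and extend the motion to a compactly supported isotopy of $\CC$. It leads through admissible maps from the identity to a map $\phi=\phi_{p,s}$. We claim that the mean of $q_\phi(b)$ over all $p$ and $s$ is at most $Ca[b]^2$.

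By \eqref{coulomb},
$$
\|P_\phi b\|_\phi^2=-\frac1{2\pi}\iint\log|\phi(x)-\phi(y)|\,b(x)b(y).
$$
On $V_j\times V_j$ the kernel is $\log|x-y|$, and $\int_{V_j}\bigl|\log|x-y|\bigr|\,dA(y)\leq Car_j^2$. By Schur's test these blocks contribute at most $Ca[b]^2$. On $V_i\times V_j$, $i\neq j$, we replace the kernel by $\log|p(i)-p(j)|$, with a total error of at most $Ce^{-a}\|b\|_{L^1}^2\leq C[b]^2$. The mean over $p$ of $\log|p(i)-p(j)|$ is a number $\kappa\in[0,\log m]$ independent of the pair $i\neq j$. Since $\sum b_j=0$, the mean of the remaining sum is
$$
-\frac\kappa{2\pi}\sum_{i\neq j}b_ib_j=\frac\kappa{2\pi}\sum_jb_j^2\leq Ca[b]^2 .
$$

Next, \eqref{coulomb} gives $L_\phi b(x)=\int_y\ell(x,y)b(y)$ with
$$
\ell(x,y)=\frac1{2\pi}\arg\frac{\phi(x)-\phi(y)}{x-y},
$$
where the argument is continued from $0$ along the isotopy. This kernel vanishes on $U_i\times U_i$. If $x\in U_i$, $y\in U_j$, $i\neq j$, and $z=(x-i)-(y-j)$, then
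$$
\ell(x,y)=\ell(i,j)+\frac1{2\pi}\Arg\Bigl(1+\frac z{p(i)-p(j)}\Bigr)-\frac1{2\pi}\Arg\Bigl(1+\frac z{i-j}\Bigr).
$$
Put $\Theta_i=\sum_{j\neq i}\ell(i,j)b_j$. Then on $U_i$ we have
$$
|L_\phi b-\Theta_i|\leq Ca^{-2}\|b\|_{L^1},\qquad|dL_\phi b|\leq C\|b\|_{L^1}.
$$
As $\phi$ is conformal on the $U_i$, it follows from \eqref{psi} and \eqref{CS} that
$$
\|d(\psi L_\phi b)\|_\phi^2\leq\frac Ca\sum_i\Theta_i^2+Cma^{-4}\|b\|_{L^1}^2\leq\frac Ca\sum_i\Theta_i^2+C[b]^2 .
$$
During a half turn which does not exchange the points starting at $i$ and $j$ with each other, their difference begins and ends real and never meets the imaginary axis. Hence $\ell(i,j)$ equals $s_{ij}/2$ if $p$ reverses the order of $i$ and $j$, and vanishes otherwise. For fixed $i$ the signs $s_{ij}$ are independent, so the mean over $s$ of $\sum_i\Theta_i^2$ is at most $\frac m4\sum_jb_j^2\leq Ca^2[b]^2$. This proves the claim.

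Now let $\Phi_\tau$ visit all the $\phi_{p,s}$ in turn. Each time it follows the isotopy, rests at $\phi_{p,s}$, and returns the same way, and all rests have equal length. The maps which occur form a compact family, on which $q_\phi(b)\leq K[b]^2$ for some $K$. Choose the parametrization so that the total time outside the rests is at most $1/K$.
\end{proof}

\subsection{Cylinders of large area}

The point of the next proposition is that the volume of the cylinder is of order $a$, while the constants do not depend on $a$.

\begin{prop} \label{prop:block}
For every configuration there are $\delta_0\in(0,1]$ and a smooth family $\phi_t$, $t\in[0,1]$, equal to the identity near both ends, with the following property. Let
$$
\mu_t=\delta(t)\omega+\frac1a\sum_{j\in J}\zeta_j(t)\nu_j
$$
be smooth in $t$, where $0<\delta(t)\leq\delta_0$, each $\zeta_j:[0,1]\to[0,1]$ is monotone and at least $\frac12$ on $[\frac14,\frac34]$, and $\max_j\zeta_j\geq\frac12$ everywhere. Then on $([0,1]\times S,\,dt^2+g(\phi_t,\mu_t))$
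\begin{enumerate}
\item every exact two-form $\beta$ satisfies $|\cH_{[0,1]}(\beta)|\leq C\|\beta\|^2$,
\item for every function $f\in H^1$ there is a constant $c$ with $\|f-c\|\leq C\|df\|$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $\phi_t=\Phi_{Nt}$, where $N$ is a multiple of four. We write $K$ for constants which depend on the configuration and on $\Phi$, but not on $N$, $\delta_0$, $\delta$ or the $\zeta_j$. We will first choose $N$ large and then $\delta_0$ small.

(1) Let $e(t)^2=\|b_t\|_{\mu_t}^2+\|\gamma_t\|_{\phi_t}^2$. We have $\mu_t\leq K\omega$ everywhere, $\mu_t\leq\delta_0\omega$ outside $V$, and $\mu_t\leq Ca^{-1}r_j^{-2}dA$ on $V_j$. Together with $\dot b=d\gamma$ this gives
\begin{equation} \label{basic}
|b_t|_-+|\dot b_t|_-\leq Ke,\qquad\|1_{S\setminus V}b_t\|_\omega\leq\sqrt{\delta_0}\,e,\qquad a[1_Vb_t]^2\leq Ce^2 .
\end{equation}
Put $\chi_t=(1-\psi)L_{\phi_t}b_t$, so that $Pb_t=Q_{\phi_t}b_t-d\chi_t$. We have $\int_S\gamma\wedge d\chi=\int_S\chi\dot b$ and $\chi_0=\chi_1=0$. Integration by parts in $t$ therefore yields
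\begin{equation} \label{split}
\tfrac12\cH_{[0,1]}(\beta)=\int_0^1\int_S\gamma_t\wedge Q_{\phi_t}b_t\,dt+\int_0^1\int_S\dot\chi_t\,b_t\,dt .
\end{equation}
The function $\dot\chi_t$ vanishes on $V$ and has $L^2(\omega)$-norm at most $KNe(t)$. By \eqref{basic} the last term is at most $KN\sqrt{\delta_0}\|\beta\|^2$ in absolute value.

For the other term we must bound $\int q_{\phi_t}(b_t)\,dt$. Regard $W_\tau=\int_0^\tau(q_{\Phi_s}-\bar q)\,ds$ as a symmetric bilinear form. It vanishes at integer $\tau$ and is bounded by $K$ with respect to $|\cdot|_-$. Integrating the derivative of $W_{Nt}(b_t,b_t)$ we find
$$
\int_0^1(q_{\phi_t}-\bar q)(b_t)\,dt=-\frac2N\int_0^1W_{Nt}(b_t,\dot b_t)\,dt\leq\frac KN\|\beta\|^2 .
$$
Fix $j_0\in J$ and write $b_t=b'+b''$ with $b'=1_Vb_t-(\int_Vb_t)\nu_{j_0}$. By \eqref{basic} we have $|\int_Vb_t|=|\int_{S\setminus V}b_t|\leq\sqrt{\delta_0}\,e$. So $a[b']^2\leq(C+K\delta_0)e^2$ and $|b''|_-^2\leq K\delta_0e^2$. Lemma \ref{lem:braid} applies to $b'$ and gives $\bar q(b_t)\leq(C+K\delta_0)e^2$. Returning to \eqref{split} we obtain
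$$
\tfrac12|\cH_{[0,1]}(\beta)|\leq\Bigl((C+K\delta_0+K/N)^{1/2}+KN\sqrt{\delta_0}\Bigr)\|\beta\|^2,
$$
and (1) follows.

(2) We may assume that $f$ is smooth. Let $f_j(t)=\int_Sf(t,\cdot)\nu_j$, let $\bar f_j$ be the mean of $f_j$ over $I'=[\frac14,\frac34]$, and let $c$ be the mean of the numbers $\bar f_j$. Set $v^2=\sum(\bar f_j-c)^2$ and $b=\sum(\bar f_j-c)\nu_j$. This form has integral zero and $[b]\leq Cv$. The interval $I'$ consists of whole periods of $\phi_t$, so Lemma \ref{lem:braid} gives
$$
v^2=2\int_{I'}\int_Sfb\,dt=-2\int_{I'}\int_Sd_Sf\wedge Q_{\phi_t}b\,dt\leq C\sqrt a\,v\,\|df\| ,
$$
where $d_S$ is the differential along $S$. Thus $v^2\leq Ca\|df\|^2$.

Between $t$ and any point of $I'$ the function $\zeta_j$ is at least $\zeta_j(t)/2$. Hence
$$
\zeta_j(t)|f_j(t)-\bar f_j|^2\leq2\int_0^1\zeta_j\int_S|\partial_tf|^2\nu_j\,dt' ,
$$
and the sum over $j$ of the right hand sides is at most $2a\|df\|^2$. Since $\phi_t$ is conformal on $V_j$, the Poincar\'e inequality of the disc bounds $\sum_j\int_S|f-f_j|^2\nu_j$ by $C\|d_Sf\|_{\phi_t}^2$. The three estimates add up to
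\begin{equation} \label{strands}
\frac1a\sum_j\int_0^1\zeta_j\int_S|f-c|^2\nu_j\,dt\leq C\|df\|^2 .
\end{equation}
At each time some $\zeta_j$ is at least $\frac12$, so the Poincar\'e inequality on $S$ gives
$$
\int_S|f-c|^2\omega\leq K\Bigl(\|d_Sf\|_{\phi_t}^2+\sum_j\zeta_j\int_S|f-c|^2\nu_j\Bigr).
$$
By \eqref{strands} the part $\delta(t)\omega$ of $\mu_t$ contributes at most $K\delta_0\|df\|^2$ to $\|f-c\|^2$. This proves (2) for small $\delta_0$.
\end{proof}

\subsection{Attaching the cylinders}

\begin{thm} \label{thm:R3}
There is a smooth complete metric on $\RR^3$ for which zero is not in the spectrum of the Laplacian on forms of any degree.
\end{thm}

\begin{proof}
For $k\geq0$ let $a_k=2^{k+4}$. Let $J_k=\{1,\dots,a_k^2\}$ for even $k$ and $J_k=\{1-a_k^2,\dots,0\}$ for odd $k$. Set $\lambda_k=a_k^{-1}\sum_{j\in J_k}\nu_j$, where the $\nu_j$ are taken with radius $e^{-a_k}$. Then $\int_S\lambda_k=a_k$. Choose a smooth even function $\zeta$ which is non-increasing on $[0,\infty)$, equals one on $[0,\frac34]$ and vanishes on $[\frac78,\infty)$. Define
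$$
\mu_t=\delta(t)\omega+\sum_{k\geq0}\zeta(t-k)\lambda_k,\qquad t\geq0 .
$$
For $t\in[k,k+1]$ this has the form required in Proposition \ref{prop:block}, with $a=a_k$ and $J=J_k\cup J_{k+1}$, provided the smooth positive function $\delta$ is chosen small enough on each interval. Give $Z_k=[k,k+1]\times S$ the metric from that proposition. Since $\phi_t=\id$ near integer times, these metrics fit together smoothly. Attach a ball $B$ along $\{0\}\times S$ and extend the metric over it. The result is a metric on $\RR^3$ with $\frac12a_k\leq\vol(Z_k)\leq4a_k$. It is complete because $|dt|=1$. For the rest of the proof $C$ may depend on this metric.

Let $f\in H^1_{\rm loc}$ satisfy $df\in L^2$, and let $c_k$ be the constant given by Proposition \ref{prop:block}(2) on $Z_k$. For $k\geq1$ and $t\in[k-\frac12,k]$ we have
$$
|c_k-c_{k-1}|\leq|f(t,x)-c_{k-1}|+\int_{k-1/2}^{k+1/2}|\partial_tf(t',x)|\,dt'+|f(t+\tfrac12,x)-c_k| .
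$$
We square this and integrate against $\lambda_k\,dt$. As $\mu_t\geq\lambda_k$ for $|t-k|\leq\frac12$, we get $a_k|c_k-c_{k-1}|^2\leq C\|df\|^2_{Z_{k-1}\cup Z_k}$. So $c_k$ converges to a limit $c$, and
$$
\sqrt{a_k}\,|c_k-c|\leq\sum_{l>k}2^{(k-l)/2}\sqrt{a_l}\,|c_l-c_{l-1}| .
$$
Young's inequality gives $\sum a_k|c_k-c|^2\leq C\|df\|^2$. Using also the Poincar\'e inequality on $B\cup Z_0$ we conclude that
\begin{equation} \label{poincare}
\|f-c\|\leq C\|df\| .
\end{equation}

Now let $\theta$ be a compactly supported one-form. On the compact manifold $B\cup Z_0$ the form $d\theta$ has a smooth primitive of norm at most $C\|d\theta\|$. Multiplying it by a fixed cut-off function we get a compactly supported one-form $\xi$ with $d\xi=d\theta$ near $B$ and $\|\xi\|+\|d\xi\|\leq C\|d\theta\|$. Lemma \ref{lem:helicity} applies to $\beta=d(\theta-\xi)$ and shows that
$$
\int\theta\wedge d\theta=\sum_k\cH_{[k,k+1]}(\beta)+2\int\xi\wedge d\theta-\int\xi\wedge d\xi .
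$$
By Proposition \ref{prop:block}(1) we have $|\langle\theta,*d\theta\rangle|\leq C\|{*d\theta}\|^2$. This inequality extends to the domain of the self-adjoint operator $*d$. By the spectral theorem $*d$ has no non-zero spectrum in $(-1/C,1/C)$.

Decompose $\theta=\theta_0+\theta_1$, with $\theta_0$ in the kernel of $*d$ and $\theta_1$ orthogonal to it. Then $\|\theta_1\|\leq C\|d\theta\|$. The closed form $\theta_0$ equals $df$ for some $f\in H^1_{\rm loc}$, and by \eqref{poincare} we can arrange that $\|f\|\leq C\|\theta_0\|$. Hence
$$
\|\theta_0\|^2=\langle\theta,df\rangle=\langle d^*\theta,f\rangle\leq C\|d^*\theta\|\,\|\theta_0\| .
$$
Altogether $\|\theta\|\leq C\|D\theta\|$, and Proposition \ref{prop:limits} completes the proof.
\end{proof}

By Lott's theorem on surfaces \cite{Lott96} there is no such metric on $\RR^2$.

\section{Detecting homology using the index}
\label{Sec:Index}

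The index theorem enters through the following result of Gromov \cite{Gromov93}, of which a proof is given in \cite{Lott96}.

\begin{prop} \label{prop:index}
If a complete $n$-dimensional manifold $(X,g)$ admits a proper Lipschitz map to $\RR^n$ of non-zero degree, then $g\notin\Rinv(X)$.
\end{prop}

It rests on the relative index theorem of Gromov and Lawson \cite{GL}, applied to the signature operator. We will show that an inverse of $D$, together with the vanishing of $H_1(X;\ZZ)$, produces such a map. As in the study of positive scalar curvature on aspherical manifolds \cite{GL,CL}, we start from a geodesic line and look at the loops which link it.

First we improve the regularity. A metric $g$ with $\iota$-bounded geometry can be replaced by a metric between $\frac12g$ and $2g$ for which every covariant derivative of the curvature satisfies a universal bound \cite[Thm. 1.12]{CFG}. By \cite{CGT} its injectivity radius is bounded below in terms of $\iota$. Having gap $\epsilon$ means that closed $L^2$ one-forms and exact $L^2$ two-forms have primitives whose norm is at most $1/\epsilon$ times their own. So the replacement changes the gap, distances and volume only by bounded factors.

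We therefore fix $\epsilon$, a lower bound for the injectivity radius, and bounds for the curvature and all its derivatives. Let $\cB$ be the class of complete three-manifolds with gap $\epsilon$ which satisfy these bounds. By Cheeger--Gromov compactness \cite{Hamilton} and Proposition \ref{prop:limits}, every pointed sequence in $\cB$ subconverges smoothly to a member of $\cB$. Non-compact members have infinite volume, so they satisfy $\Delta\geq\epsilon^2$ in all degrees. From now on $C$ denotes constants depending on $\cB$. The first lemma is an estimate of Agmon type \cite{Agmon}.

\begin{lemma} \label{lem:decay}
Let $X\in\cB$ be non-compact and let $\beta$ be a smooth form supported in a ball $B(y,2)$. Then
$$
|d^*\Delta^{-1}\beta|(x)\leq C\|\beta\|_{C^1}e^{-\epsilon\dist(x,y)/2}.
$$
\end{lemma}

\begin{proof}
Let $\alpha=\Delta^{-1}\beta$ and $w=\frac\epsilon2\min(\dist(\cdot,y),T)$. From \eqref{leibniz} we get
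$$
\langle e^w\alpha,e^w\beta\rangle=\langle D(e^{2w}\alpha),D\alpha\rangle=\|D(e^w\alpha)\|^2-\|dw\cdot e^w\alpha\|^2\geq\tfrac34\epsilon^2\|e^w\alpha\|^2 .
$$
So $\|e^w\alpha\|\leq C\|\beta\|$. Let $T\to\infty$ and apply interior elliptic estimates near $x$.
\end{proof}

\begin{prop} \label{prop:line}
If $X\in\cB$ contains a line, that is a distance minimizing geodesic $\sigma:\RR\to X$, then $H_1(X;\ZZ)\neq0$.
\end{prop}

\begin{proof}
Let $r$ be the distance from $\sigma$. Since $\sigma$ is minimizing and the geometry is bounded, there is $r_0\in(0,\frac12)$ such that Fermi coordinates $(t,z)$ identify $\{r\leq2r_0\}$ with $\RR\times\{|z|\leq2r_0\}$, with uniform bounds on all derivatives. Let $\beta$ be the pullback under $z$ of a two-form of integral one supported in $\{|z|<r_0\}$. Use a translation invariant partition of unity in $t$ to write $\beta=\sum_{j\in\ZZ}\beta_j$, with $\beta_j$ supported in $B(\sigma(j),2)$. Set
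$$
\theta=\sum_jd^*\Delta^{-1}\beta_j .
$$
If $\sigma(t_0)$ is a point of the line nearest to $x$ then
$$
\dist(x,\sigma(j))\geq\max(r,|j-t_0|-r)\geq\tfrac13(r+|j-t_0|).
$$
By Lemma \ref{lem:decay} the series converges locally uniformly, and
\begin{equation} \label{thetadecay}
|\theta|\leq Ce^{-\epsilon r/6}.
\end{equation}
For the partial sums $\beta^N=\sum_{|j|\leq N}\beta_j$ we have
$$
dd^*\Delta^{-1}\beta^N=\beta^N-d^*\Delta^{-1}d\beta^N .
$$
The form $d\beta^N$ is uniformly $C^1$-bounded and supported in the two balls $B(\sigma(\pm N),2)$. So the last term tends to zero locally uniformly, again by Lemma \ref{lem:decay}. Hence $d\theta=\beta$ and $d^*\theta=0$. In particular $\theta$ is smooth.

Suppose that $H_1(X;\ZZ)=0$. A loop in $\{r\geq r_0\}$ then bounds an integral chain in $X$. By Stokes' theorem the period of $\theta$ along the loop is the intersection number of this chain with $\sigma$. So on $\{r\geq r_0\}$ we have $\theta=d\vartheta$ for a map $\vartheta$ to $\RR/\ZZ$, which has degree one on a meridian of $\sigma$. Choose a $1$-Lipschitz function $h$ on $X$ with $h(\sigma(t))=t$, and define
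$$
F=\bigl(h,\ \max(r-r_0,0)\,e^{2\pi i\vartheta}\bigr):X\to\RR\times\CC .
$$
This map is Lipschitz, because $r|\theta|$ is bounded by \eqref{thetadecay}. It is proper, because $|h(x)-t_0|\leq r(x)$. The preimage of $\RR\times\{|z|\leq r_0\}$ is the tube $\{r\leq2r_0\}$, and $F$ maps its boundary to the boundary. On the tube $h-t$ is bounded, and the second component of $F$ has degree one on each meridian disc. Thus $F$ has degree $\pm1$. Since $D$ is invertible this contradicts Proposition \ref{prop:index}.
\end{proof}

A loop which is homologically non-trivial in a limit might become trivial in the approximating manifolds. To exclude this we use linking numbers. Let $X\in\cB$ be compact or not. The Laplacian on two-forms is invertible, and its inverse preserves closed forms. For a closed $L^2$ two-form $\beta$, the form $G\beta=d^*\Delta^{-1}\beta$ is therefore the unique $L^2$ one-form with $DG\beta=\beta$. It satisfies $\|G\beta\|\leq\|\beta\|/\epsilon$.

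A \emph{Thom form} of an embedded solid torus $T\subset X$ is a smooth closed two-form $\beta$, supported in the interior of $T$, with integral one over a meridian disc. As in the last proof, Stokes' theorem gives
\begin{equation} \label{integral}
\int_bG\beta\in\ZZ\quad\text{if $b$ is an integral cycle in $X\setminus T$ which bounds in $X$.}
\end{equation}
A \emph{pair} consists of Thom forms $\beta,\beta'$ of two disjoint solid tori $T,T'$. Its linking number is
$$
\lk(\beta,\beta')=\int_XG\beta\wedge\beta'=\int_{b'}G\beta ,
$$
where $b'$ is the suitably oriented core of $T'$. The two integrals agree since $G\beta$ is closed on $T'$.

\begin{lemma} \label{lem:nondeg}
If $X\in\cB$ is non-compact and $H_1(X;\ZZ)\neq0$, then $X$ contains a pair whose linking number is not an integer.
\end{lemma}

\begin{proof}
Let $T$ be a solid torus whose core is non-zero in $H_1(X;\ZZ)$, and let $\beta$ be a Thom form of $T$. It suffices to find a loop outside $T$ along which $G\beta$ has a non-integral period, since such a loop can be made embedded.

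If there is none, then $G\beta=d\vartheta$ for a map $\vartheta$ from the closure of $X\setminus T$ to $\RR/\ZZ$. Extend $e^{2\pi i\vartheta}$ to a smooth function $f:X\to\CC$. The closed form $df$ lies in $L^2$, and it is bounded by Lemma \ref{lem:decay}. As $D$ is invertible, $df$ is the differential of an $L^2$ function. So $f-c\in L^2$ for some constant $c$. Since $f$ is Lipschitz and the geometry is bounded, $f$ tends to $c$ at infinity.

Choose a regular value $v$ of $\vartheta$ and of $\vartheta|_{\partial T}$ with $e^{2\pi iv}\neq c$. Then $\vartheta^{-1}(v)$ is a compact oriented surface with boundary in $\partial T$. The map $\vartheta$ has degree one on a meridian, so this boundary is homologous in $T$ to the core, up to sign. This contradicts the choice of $T$.
\end{proof}

\begin{prop} \label{prop:pairs}
There is $\rho\geq1$ with the following property. Let $X\in\cB$ and $x\in X$, and suppose some point has distance $\rho$ from $x$. Then $B(x,\rho)$ contains the solid tori of a pair with
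$$
\|\beta\|\leq\rho,\qquad\|\beta'\|\leq\rho,\qquad\dist(\lk(\beta,\beta'),\ZZ)\geq1/\rho .
$$
\end{prop}

\begin{proof}
Suppose that for each positive integer $j$ the statement with $\rho=j$ fails for some $(X_j,x_j)$. Let $y_j$ be the midpoint of a minimizing geodesic of length $j$ starting at $x_j$. A subsequence of $(X_j,y_j)$ converges to a manifold $X\in\cB$ which contains a line. By Proposition \ref{prop:line} and Lemma \ref{lem:nondeg} there is a pair $(\beta,\beta')$ in $X$ with non-integral linking number.

Transplant it to pairs $(\beta_j,\beta_j')$ in $X_j$. These lie at bounded distance from $y_j$ and have bounded norms. So the forms $G\beta_j$ are bounded in $L^2$. Pulled back to $X$, a subsequence of them converges weakly on compact sets to an $L^2$ one-form $\theta$ with $D\theta=\beta$. By uniqueness $\theta=G\beta$, and hence $\lk(\beta_j,\beta_j')\to\lk(\beta,\beta')$. For large $j$ the pair $(\beta_j,\beta_j')$ has all the required properties with $\rho=j$, a contradiction.
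\end{proof}

\begin{thm} \label{thm:zero}
Let $(X,g)$ be a three-manifold of bounded geometry with $g\in\Rinv(X)$. Then there is $R>0$ such that every ball of radius $R$ contains a loop which is non-zero in $H_1(X;\ZZ)$. In particular, zero lies in the spectrum of the Laplacian on forms of every simply connected three-manifold of bounded geometry.
\end{thm}

\begin{proof}
The manifold is non-compact, and we may assume that it lies in a class $\cB$. In a given ball of radius $\rho$ take the pair from Proposition \ref{prop:pairs}. By \eqref{integral} the core of its second solid torus does not bound in $X$.
\end{proof}

This proves Gromov's conjecture for uniformly contractible three-manifolds of bounded geometry. It also recovers the known result for universal covers of closed three-manifolds, without using geometrization. Theorem \ref{thm:R3} shows that bounded geometry cannot be omitted.

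\section{Spectral gaps and torsion homology}
\label{Sec:Torsion}

We now count the homology classes generated by the loops of Proposition \ref{prop:pairs}.

\begin{thm} \label{thm:torsion}
For all $\epsilon,\iota>0$ there are $c,v_0>0$ such that the following holds. If $X$ is a three-manifold with $\iota$-bounded geometry, gap $\epsilon$ and $v_0\leq\vol(X)\leq\infty$, then
$$
|H_1(X;\ZZ)|\geq e^{c\vol(X)} .
$$
\end{thm}

For closed $X$ the group $H_1(X;\ZZ)$ is finite, and the exponential rate is optimal. Indeed, $X$ is homotopy equivalent to a simplicial complex of bounded degree with $O(\vol(X))$ vertices, and Hadamard's inequality then bounds the torsion exponentially from above. A gap on coexact one-forms alone would not suffice, as is shown by the hyperbolic integral homology spheres constructed in \cite{AAGLZ}. Our constants come from a compactness argument and are not explicit. The counting below resembles the way homoclinic points produce entropy in algebraic dynamics \cite{LS}.

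\begin{cor}
If $X$ is a non-compact three-manifold of bounded geometry and $H_1(X;\ZZ)$ is finite, then zero lies in the spectrum of the Laplacian on one-forms.
\end{cor}

\begin{proof}
Otherwise $X$ has a gap, and Theorem \ref{thm:torsion} applies with $\vol(X)=\infty$.
\end{proof}

\begin{cor}
For every $\epsilon>0$ there is $c>0$ such that all but finitely many closed hyperbolic three-manifolds $X$ with gap $\epsilon$ satisfy $|H_1(X;\ZZ)|\geq e^{c\vol(X)}$. In particular only finitely many of them are integral homology spheres.
\end{cor}

\begin{proof}
On an embedded tube of radius $T>1$ around a closed geodesic the metric is $dr^2+\cosh^2r\,ds^2+\sinh^2r\,d\phi^2$. If $f$ is supported in $(1,T)$, the form $\theta=f(r)\,ds$ is coclosed and
$$
\frac{\|D\theta\|^2}{\|\theta\|^2}=\frac{\int f'(r)^2\tanh r\,dr}{\int f(r)^2\tanh r\,dr}.
$$
So $T$ is bounded in terms of $\epsilon$. Sufficiently short geodesics have arbitrarily wide tubes \cite{Meyerhoff}, and hence the injectivity radius is bounded below in terms of $\epsilon$. Theorem \ref{thm:torsion} now applies unless $\vol(X)<v_0$. By Cheeger's finiteness theorem and Mostow rigidity this leaves finitely many exceptions.
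\end{proof}

\subsection{The linking matrix}

Let $\cB$ and $\rho$ be as in Section \ref{Sec:Index}, and fix $R>\max(4\rho,4\rho^3/\epsilon^2)$. Let $X\in\cB$, and let $x_1,\dots,x_k$, $k\geq2$, be points of $X$ with mutual distances at least $R$. In each ball $B(x_i,\rho)$ choose a pair $(\beta_i,\beta_i')$ as in Proposition \ref{prop:pairs}, and let $b_i$ be the core of its second solid torus. Define the matrix
$$
A_{ij}=\int_XG\beta_i\wedge\beta_j'=\int_{b_j}G\beta_i ,
$$
and let $E$ be obtained from $A$ by setting the diagonal entries to zero.

\begin{lemma} \label{lem:offdiag}
The operator norm of $E$ on Euclidean $\RR^k$ is less than $1/\rho$.
\end{lemma}

\begin{proof}
Let $s$ be a diagonal matrix with entries $s_i=\pm1$. The balls $B(x_i,\rho)$ are at least $R/2$ apart. So there is a Lipschitz function $w:X\to[-1,1]$ with $w=s_i$ on $B(x_i,\rho)$ and $|dw|\leq4/R$.

For $u,v\in\RR^k$ set $\beta=\sum v_i\beta_i$ and $\beta'=\sum u_j\beta_j'$. The summands have disjoint supports, so $\|\beta\|\leq\rho|v|$ and $\|\beta'\|\leq\rho|u|$. The form $w\beta=\sum s_iv_i\beta_i$ is closed, and by \eqref{leibniz} the one-form $\eta=wG\beta-G(w\beta)$ satisfies $D\eta=dw\cdot G\beta$. Using the gap twice we get
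$$
\|\eta\|\leq\frac4{\epsilon R}\|G\beta\|\leq\frac{4\rho}{\epsilon^2R}|v| .
$$
Therefore
$$
\Bigl|\sum_{i,j}v_i(s_j-s_i)A_{ij}u_j\Bigr|=\Bigl|\int_X\eta\wedge\beta'\Bigr|\leq\frac{4\rho^2}{\epsilon^2R}|u|\,|v| .
$$
Thus $A-sAs=(As-sA)s$ has norm at most $4\rho^2/(\epsilon^2R)<1/\rho$. The mean of $A-sAs$ over all choices of $s$ is $E$.
\end{proof}

\begin{lemma} \label{lem:independent}
The $2^k$ sums $\sum_{i\in I}b_i$, $I\subset\{1,\dots,k\}$, represent distinct elements of $H_1(X;\ZZ)$.
\end{lemma}

\begin{proof}
Otherwise there is a non-zero $u\in\{-1,0,1\}^k$ for which $\sum u_jb_j$ bounds. By \eqref{integral} every entry
$$
(Au)_i=A_{ii}u_i+(Eu)_i
$$
is then an integer. The diagonal entries $A_{ii}=\lk(\beta_i,\beta_i')$ have distance at least $1/\rho$ from $\ZZ$. So $|(Eu)_i|\geq1/\rho$ whenever $u_i\neq0$. It follows that $|Eu|\geq|u|/\rho$, which contradicts Lemma \ref{lem:offdiag}.
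\end{proof}

\subsection{Proof of Theorem \ref{thm:torsion}}

As explained in Section \ref{Sec:Index}, we may assume that $X$ lies in a class $\cB$ determined by $\epsilon$ and $\iota$. This changes the volume by a bounded factor. Let $v$ be an upper bound for the volumes of balls of radius $R$ in members of $\cB$, and assume that $\vol(X)\geq2v$. Choose a maximal set of points with mutual distances at least $R$. The balls of radius $R$ around them cover $X$, so there are at least $\vol(X)/v$ points. Applying Lemma \ref{lem:independent} to finite subsets of this set gives
$$
|H_1(X;\ZZ)|\geq2^{\vol(X)/v},
$$
which proves the theorem. \qed

\end{document}
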